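\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Li}{Li}
\DeclareMathOperator{\tr}{tr}
\def\Z{\mathbb{Z}}
\def\C{\mathbb{C}}
\def\E{\mathbb{E}}
\def\h{\mathfrak{h}}
\def\one{\mathbf{1}}
\def\cA{\mathcal{A}}
\def\cB{\mathcal{B}}
\def\cD{\mathcal{D}}
\def\cF{\mathcal{F}}
\def\cL{\mathcal{L}}
\def\cP{\mathcal{P}}
\def\cR{\mathcal{R}}
\def\cT{\mathcal{T}}
\def\cV{\mathcal{V}}
\def\cY{\mathcal{Y}}
\def\lla{\langle\!\langle}
\def\rra{\rangle\!\rangle}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\begin{document}

\title[Hirota equations for all $\C P^1$ orbifolds]{Hirota equations for the Dubrovin-Zhang hierarchy and the total descendent potential of arbitrary $\C P^1$ orbifolds}
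\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct explicit Hirota quadratic equations for every orbifold projective line, with any number of orbifold points and any sign of the Euler characteristic. They involve all descendent times, including the logarithmic ones. We prove that their formal solutions are exactly the tau functions of the Dubrovin-Zhang hierarchy of the orbifold. In particular they are satisfied by the total descendent potential.
\end{abstract}
\maketitle

\section*{Introduction}

The Dubrovin-Zhang hierarchy~\cite{DZ} of a target space is an integrable system that has the total descendent potential among its tau functions. Its equations are built from the Gromov-Witten invariants themselves, so one looks for an independent description, for instance by explicit Hirota quadratic equations (HQE). The natural targets in dimension one are the orbifolds obtained from $\C P^1$ by adding $n$ orbifold points of orders $a_1,\dots,a_n\geq2$. They are called Fano, elliptic or hyperbolic according to whether
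\[
\chi=2-n+\frac1{a_1}+\dots+\frac1{a_n}
\]
is positive, zero or negative.

For $n\leq2$ the picture is complete. Milanov and Tseng~\cite{MT} found HQE for the total descendent potential, and Carlet and van de Leur~\cite{CvL} proved that they are equivalent to the extended bigraded Toda hierarchy~\cite{Car}. The word ``extended'' refers to the logarithmic flows, whose times are coupled to the descendents of the unit.

The Fano orbifolds are labelled by the ADE Dynkin diagrams, type A being the case $n\leq 2$. Milanov, Shen and Tseng~\cite{MST} proved that their potentials solve Kac-Wakimoto hierarchies in which the logarithmic times are frozen, and asked whether this approach gives the Dubrovin-Zhang hierarchy. Cheng and Milanov added the logarithmic flows in type D, obtained Lax equations, and raised the problem of HQE for all orbifold lines~\cite{CM1,CM2}. Recently Milanov~\cite{Mil26} found HQE for the three elliptic orbifolds with $n=3$, again with frozen logarithmic times. As far as we know, the logarithmic flows have not been constructed in Hirota form in type E or in the elliptic case, and no HQE are known for $\chi<0$ or $n\geq4$.

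In this work we give one system of HQE, in all the times, for every $n$ and all $a_1,\dots,a_n$, and prove that it is equivalent to the Dubrovin-Zhang hierarchy (Theorem~\ref{main}).

For $\chi<0$ the relevant lattice is indefinite, and we use no Casimir element. We sum over the whole lattice and average over the oscillators with a Gaussian weight. This is modelled on the product of two $\Z_2$ twist fields~\cite{DFMS} exchanging the factors of $\tau\otimes\tau$. The sum converges in the Novikov variable, because the lattice vectors of given rank and bounded norm are finite in number modulo an isotropic vector. To include the logarithmic times we restrict to a $\lambda$-dependent hyperplane, a variant of the devices in~\cite{Mil07,Tak,CvL}, and we enlarge the space of periods by two dual directions. Similar directions occur in toroidal hierarchies~\cite{Bil} and in the Virasoro term of~\cite{Mil26}. The proof that the potential is a solution follows Givental's method~\cite{Giv2,GM}, with the coefficients of~\cite{FGM} and the vertex algebra language of~\cite{BM}.

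The equations and the theorem are stated in section~1. In section~2 we show that a solution of the HQE is determined by its initial data. In section~3 we prove that every tau function of the Dubrovin-Zhang hierarchy is a solution. Section~4 gives a finite form of the equations in the Fano case.

\section{The Hirota quadratic equations for an orbifold line}

\subsection{The Dubrovin-Zhang hierarchy}\label{s:dz}

The orbifold cohomology $H$ has dimension $N=2+\sum(a_k-1)$. It has a basis $\one$, $P$, $\phi_{k,p}$ ($1\leq p<a_k$) of degrees $0$, $1$, $p/a_k$, with $(\one,P)=1$ and $(\phi_{k,p},\phi_{k,a_k-p})=1/a_k$. Put $\theta=\frac12-\deg$ and $\rho=\chi P\cup{}$. The times are the coordinates of $t=\sum t_lz^l\in H[z]$, and $x$ is the coefficient of $\one$ in $t_0$. The total descendent potential is $\cD=\exp(\cF/\epsilon^2)$, where $\cF\in\C[[t,\epsilon,Q]]$ counts the invariants of genus $g$ and degree $d$ with weight $\epsilon^{2g}Q^d$.

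We call $\tau=\exp(F/\epsilon^2)$, $F\in\C[[t,\epsilon,Q]]$, \emph{admissible} if the second derivatives of $F$ in $t$ vanish at $t=\epsilon=Q=0$. Let $w=(\partial_x\partial_\phi F)_\phi$, where $\phi$ runs over the basis of $H$, and let $\cR=\C[[w,Q]][w_x,w_{xx},\dots][[\epsilon]]$. By the polynomiality theorem (\cite{BPS} in the semisimple case, \cite{BS,BLS,BSS} in general) there are $\Omega_{v,v'}\in\cR$ such that
\begin{equation}\label{dz}
\partial_v\partial_{v'}F=\Omega_{v,v'}(w,w_x,\dots),\qquad v,v'\in H[z],
\end{equation}
holds for $F=\cF$. A \emph{tau function of the Dubrovin-Zhang hierarchy} is an admissible solution of~\eqref{dz}. Its \emph{initial datum} is the restriction of $w$ to $t=x\one$. Since the flows commute, every element of $\C[[x,\epsilon,Q]]^N$ without constant term is the initial datum of a tau function.

By the string equation the jets of $w$ for $F=\cF$ are, after subtracting constants, formal coordinates on the space of times. Hence an element of $\cR$ that vanishes on this solution is zero.

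\subsection{Periods}

Let $K$ be the lattice of integer vectors $\alpha=(\nu,r,\ell)$, where $\nu=(\nu_{k,j})$, $1\leq k\leq n$, $0\leq j<a_k$, and $\sum_j\nu_{k,j}=r$ for every $k$. We call $r$ the rank and set
\[
\deg\alpha=\ell+\sum_{k,j}\frac{j\,\nu_{k,j}}{a_k},\qquad
(\alpha|\alpha')=\sum_{k,j}\nu_{k,j}\nu'_{k,j}+(2-n)rr'.
\]
This form is even and $\delta=(0,0,1)$ lies in its kernel. (The lattice is the $K$-group of the orbifold, and its periods below are those given by the $\Gamma$-integral structure, as in~\cite{MST}. We will not use this.)

Let $\h_k\subset\C^{a_k}$ be the hyperplane of vectors with zero sum, with the standard form. Let $\h$ be the orthogonal sum of the $\h_k$ and of a space with basis $A,B,A^*,B^*$, whose nonzero products are
\[
(A|A^*)=-1,\qquad (B|B^*)=1,\qquad (B|B)=-\chi .
\]
Denoting by $\bar\nu_k$ the projection of $\nu_k$ to $\h_k$, we embed $K_\C=K\otimes\C$ isometrically in $\h$ by
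\[
\alpha\mapsto r(B+\chi B^*)+(2\pi i\deg\alpha-r\log Q)A+\sum_k\bar\nu_k .
\]
Then $\h=K_\C\oplus\C A^*\oplus\C B^*$ is nondegenerate, and $\delta=2\pi iA$.

Put $\zeta_{k,j}=\exp((\log\lambda+2\pi ij)/a_k)$. The periods $I^{(l)}_g(\lambda)\in H$, for $l\in\Z$, are linear in $g\in\h$ and defined by
\begin{gather*}
I^{(-1)}_A=P,\qquad I^{(0)}_B=\one,\qquad I^{(0)}_{B^*}=\frac P\lambda,\qquad I^{(0)}_{A^*}=\Big(\one+\frac{\chi P}\lambda\Big)\log\lambda,\\
I^{(0)}_\nu=\sum_{j,p}\nu_j\,\zeta_{k,j}^{-p}\,\phi_{k,p}\quad(\nu\in\h_k),
\end{gather*}
and by $\partial_\lambda I^{(l)}=I^{(l+1)}$, primitives being taken without constant term. One checks that
\begin{equation}\label{calib}
(\lambda-\rho)I_g^{(l+1)}=(\theta-l-\tfrac12)I_g^{(l)}
\end{equation}
for all $l$ if $g\in K_\C$, and for $l\geq1$ if $g\in\h$. We write $f_g=\sum_lI^{(l)}_g(-z)^l$ and $p_g=(I_g^{(-1)},\one)$. Thus $p_\alpha=r\chi\log\lambda+2\pi i\deg\alpha-r\log Q$.

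\subsection{Vertex operators}

For $f=\sum I^{(l)}(-z)^l$ let $f^+$ be the part with $l\geq0$, and let $\langle f,t\rangle=\sum_{l\geq0}(I^{(-l-1)},t_l)$. The vertex operator of $f$ is
\[
\Gamma^f\tau(t)=e^{\langle f,t\rangle/\epsilon}\,\tau(t-\epsilon f^+).
\]
We have $\Gamma^f\Gamma^{f'}=e^{T(f,f')}\Gamma^{f+f'}$ with $T(f,f')=-\langle f',f^+\rangle$. A telescoping sum shows that $T_{g,h}(\lambda,\mu)=T(f_g(\lambda),f_h(\mu))$ satisfies
\begin{equation}\label{transl}
(\partial_\lambda+\partial_\mu)T_{g,h}=-\big(I_g^{(0)}(\lambda),I_h^{(0)}(\mu)\big).
\end{equation}
For $\alpha=(\nu,r,\ell)$ and $\beta=(\nu',r',\ell')$ in $K$, and $\lambda>\mu>0$, we find
\begin{align*}
T_{\alpha,\beta}&=\sum_{k,j,j'}\nu_{k,j}\nu'_{k,j'}\log\Big(1-\frac{\zeta_{k,j'}(\mu)}{\zeta_{k,j}(\lambda)}\Big)+(2-n)rr'\log\Big(1-\frac\mu\lambda\Big)-rp_\beta(\mu),\\
T_{B^*,\beta}&=r'\log(1-\mu/\lambda),\\
T_{A^*,\beta}&=(A^*|\beta)\log(\lambda-\mu)-r'\chi\Big(\frac{\log^2\lambda+\log^2\mu}2+\Li_2\Big(1-\frac\lambda\mu\Big)+\frac{\pi^2}6\Big).
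\end{align*}
The first two formulas are obtained by summing the series, the third from~\eqref{transl} and the behaviour at $\mu=0$.

For $g,h\in\h$ let $G_{g,h}(\lambda,\mu)=G_{h,g}(\mu,\lambda)$ be the solution of~\eqref{transl} that is a power series in $\lambda-\mu$, with coefficients depending on $\lambda+\mu$, such that the coefficients of positive order tend to zero at infinity. It is obtained by termwise integration and is unique up to a constant symmetric form on $\h$. By the formulas above,
\begin{equation}\label{TG}
T_{g,\beta}=(g|\beta)\log(\lambda-\mu)+G_{g,\beta}+c(g,\beta),\qquad g\in\h,\ \beta\in K_\C,
\end{equation}
with $c$ constant. We normalize $G$ so that $c$ is antisymmetric on $K$; the remaining freedom plays no role. Antisymmetrizing $T_{\alpha,\beta}$ gives
\begin{equation}\label{omega}
c(\alpha,\beta)=-\frac{\pi i}2\,\omega(\alpha,\beta),\qquad
\omega(\alpha,\beta)=\sum_{k,j,j'}\sgn(j'-j)\,\nu_{k,j}\nu'_{k,j'}+2(r\ell'-r'\ell).
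\end{equation}
Note that $\omega(\alpha,\beta)\equiv(\alpha|\beta)$ mod $2$. The function $b_\alpha=\exp G_{\alpha,\alpha}(\lambda,\lambda)$ is
\[
b_\alpha=Q^{r^2}\lambda^{-(\alpha|\alpha)-\chi r^2}e^{-2\pi ir\deg\alpha}\prod_k\Big(a_k^{-\sum_j\nu_{k,j}^2}\prod_{j\neq j'}\big(1-e^{2\pi i(j'-j)/a_k}\big)^{\nu_{k,j}\nu_{k,j'}}\Big).
\]

\subsection{Hirota quadratic equations}

Let $s$ be a formal variable. For a function $\varphi(\lambda)$ define $\varphi_{[j]}=s^j\varphi^{(j)}(\lambda)/j!+O(s^{j+2})$ by
\[
\varphi\big(\lambda+s(q+q^{-1})\big)=\varphi_{[0]}+\sum_{j\geq1}\varphi_{[j]}\,(q^j+q^{-j}).
\]
For a sequence $\xi=(\xi_0,\xi_1,\dots)$ in $\h$ put
\[
f_\xi=\sum_j(f_{\xi_j})_{[j]},\qquad G(\xi,\xi')=\sum_{j,j'}(G_{\xi_j,\xi'_{j'}})_{[j][j']},\qquad Z(\xi)=e^{G(\xi,\xi)}\,\Gamma^{f_\xi}\otimes\Gamma^{-f_\xi},
\]
where the two brackets act on the two arguments of $G$. Let $\Delta_j$ be the Laplacian of $\h$ in the variable $\xi_j$. Let $\E$ be the formal Gaussian average, which applies $\exp(\frac12\sum_{j\geq1}j\Delta_j)$ and then sets $\xi_1=\xi_2=\dots=0$. Our bilinear operator is
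\begin{equation}\label{hqe}
\cB(\lambda,s)=\sum_{\alpha\in K/\Z\delta}(-1)^{(\alpha|\alpha)/2}\,s^{(\alpha|\alpha)}\;\E\,Z(\alpha,\xi_1,\xi_2,\dots).
\end{equation}
We apply it to $\tau\otimes\tau$, evaluate at $(t+\frac\epsilon2y,\,t-\frac\epsilon2y)$, and impose
\begin{equation}\label{constr}
\langle f_A,y\rangle_{[0]}=m,\qquad m\in\Z .
\end{equation}
This constraint is used to eliminate the coefficient of $\one$ in $y_0$, by a substitution which is polynomial in $\lambda$. Replacing $\alpha$ by $\alpha+\delta$ multiplies $Z$ by $e^{2\pi i(m-r)}=1$, so the terms of~\eqref{hqe} are well defined.

For admissible $\tau$ we have
\begin{equation}\label{expand}
\frac{Z(\xi)(\tau\otimes\tau)}{\tau(t)^2}=\exp\Big(G(\xi,\xi)+\langle f_\xi,y\rangle+\sum_{j\geq1}\frac{2\epsilon^{2j-2}}{(2j)!}\,\partial^{2j}_{y/2-f_\xi^+}F(t)\Big).
\end{equation}
The term of $\alpha$ is therefore $Q^{r(r-m)}s^{(\alpha|\alpha)}$ times a power series in $Q,s,\epsilon,t,y$. Its coefficients are Laurent series in a root of $\lambda^{-1}$, polynomial in $\log\lambda$. Since $(\alpha|\alpha)=\chi r^2+\sum(\bar\nu_k|\bar\nu_k)$, only finitely many $\alpha\in K/\Z\delta$ contribute to given powers of $Q$ and $s$.

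We call such a series \emph{regular} if all its coefficients are polynomials in $\lambda$. We say that $\tau$ \emph{satisfies the HQE} if $\tau^{-2}\cB(\tau\otimes\tau)$ is regular for every $m\in\Z$.

\begin{theorem}\label{main}
For any $n\geq0$, any $a_1,\dots,a_n\geq2$ and any admissible $\tau$, the following are equivalent:
\begin{enumerate}
\item[(a)] $\tau$ is a tau function of the Dubrovin-Zhang hierarchy of the orbifold;
\item[(b)] $\tau$ satisfies the HQE;
\item[(c)] the coefficient of $s^2$ in $\tau^{-2}\cB(\tau\otimes\tau)$ is regular for $m=0,1,2$.
\end{enumerate}
In particular $\cD$ satisfies the HQE. Up to the exponential of an affine function of $t$, it is the only admissible solution with initial datum $w_\phi=(x\one,\phi)$.
\end{theorem}

\section{From Hirota equations to initial data}

In this section we prove that condition (c) and the initial datum determine the second derivatives of $F$.

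\subsection{Coordinates}

Split $H[z]=\C\one\oplus\cL\oplus\cP\oplus\cT$ as follows. The spaces $\cL$ and $\cP$ have bases $v^0_j=j!\,z^j\one$ and $v^P_j=j!\,z^{j-1}P$, $j\geq1$. The space $\cT$ has the basis
\[
v_{k,j}=a_k\,\tfrac p{a_k}\big(\tfrac p{a_k}+1\big)\cdots\big(\tfrac p{a_k}+l\big)z^l\phi_{k,p},\qquad j=p+la_k.
\]
Let $y^0_0,y^0_j,y^P_j,y_{k,j}$ be the corresponding coordinates of $y$, and put
\begin{gather*}
Y_0=\sum_{j\geq0}y^0_j\lambda^j,\qquad Y_P=\sum_j y^P_j\lambda^j,\qquad Y_k(\zeta)=\sum_j y_{k,j}\zeta^j,\\
V_P=\sum_j\frac{\lambda^{-j}}jv^P_j,\qquad V_k(\zeta)=\sum_j\frac{\zeta^{-j}}jv_{k,j}.
\end{gather*}
Then $\langle f_A,y\rangle=Y_0$ and $\langle f_B,y\rangle=Y_P$, while $f_A^+=0$, $f_B^+=\one$, $f_{B^*}^+=V_P$, and
\[
f^+_{A^*}\equiv\one\log\lambda-\sum_{j\geq1}\frac{\lambda^{-j}}jv^0_j\pmod{\cP}.
\]
For $\nu\in\h_k$ we have $\langle f_\nu,y\rangle=\sum\nu_jY_k(\zeta_{k,j})$ and $f_\nu^+=\sum\nu_jV_k(\zeta_{k,j})$.

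\subsection{The linearized equations}\label{s:lin}

Let $F$ and $\bar F$ give two admissible solutions of (c). Assign weight $1$ to $t$ and $Q$, and weight $2$ to $\epsilon$. Let $\Phi$ be the part of lowest weight of the Hessian of $F-\bar F$, regarded as a symmetric form on $H[z]$.

Subtract the two equations and take the part of lowest weight. Only the $\alpha$ with minimal $r(r-m)$ remain. These have $r=0$ for $m=0$, $r\in\{0,1\}$ for $m=1$, and $r=1$ for $m=2$. The exponential of the last sum in~\eqref{expand} is replaced by
\[
\tfrac14\Phi(y,y)+\Phi(f_\xi^+-y,f_\xi^+).
\]
The first summand multiplies the leading term of the equation for $F$ itself, so its contribution is regular and we drop it.

Now take the coefficient of $s^2$. In rank zero it comes from $\alpha=0$, through $\Delta_1$, and from the vectors of norm $2$. With a dot for $\partial_\lambda$, taken before imposing $Y_0=m$, it equals
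\[
R_m=-\big(\dot Y_P+\chi\langle\dot f_{B^*},y\rangle\big)\Phi(y,\dot V_P)+\dot Y_0\,\Phi(y,\dot f_{A^*}^+)+\chi\Phi(\dot V_P,\dot V_P)+R_m^{\rm tw},
\]
where
\[
R_m^{\rm tw}=\sum_g\Big(\Phi(\dot f_g^+,\dot f_g^+)-\langle\dot f_g,y\rangle\Phi(y,\dot f_g^+)\Big)-\sum_{\substack{r=0\\(\alpha|\alpha)=2}}b_\alpha e^{\langle f_\alpha,y\rangle}\Phi(f_\alpha^+-y,f_\alpha^+)
\]
and $g$ runs over an orthonormal basis of $\bigoplus\h_k$. All we need about $R^{\rm tw}_m$ is that it is affine in $y^P$, is independent of $y^P$ if $\Phi(\cP,\cT)=0$, and vanishes if $\Phi(\cT,\cdot)=0$.

In rank one we have $(\alpha|\alpha)\geq2$, with equality when each $\nu_k$ is a coordinate vector. Let $\Av$ be the average over all choices of roots $\zeta_k^{a_k}=\lambda$. Up to the factor $Q^{1-m}$, the rank one contribution is
\[
\Pi_m=-\lambda^{-2}\Av\big[(\lambda^{2-n}\zeta_1\cdots\zeta_n)^{m-1}e^Y\,\Phi(f^+-y,f^+)\big].
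\]
Here $f^+=\one+\chi V_P+V$, with $V=\sum V_k(\zeta_k)$, and
\[
Y=Y_P+\sum_kY_k(\zeta_k)-\chi\sum_{j\geq1}\big(1+\tfrac12+\dots+\tfrac1j\big)y^0_j\lambda^j .
\]
We conclude that
\begin{equation}\label{lin}
R_0,\qquad R_1+\Pi_1,\qquad \Pi_2\qquad\text{are regular.}
\end{equation}

\begin{lemma}\label{l:lin}
If a symmetric form $\Phi$ on $H[z]$ satisfies~\eqref{lin} and $\Phi(\one,H)=0$, then $\Phi=0$.
\end{lemma}

\begin{proof}
The algebra $\C((\lambda^{-1}))[\zeta_1,\dots,\zeta_n]/(\zeta_k^{a_k}-\lambda)$ is free over $\C((\lambda^{-1}))$ on the monomials $\prod\zeta_k^{e_k}$, $0\leq e_k<a_k$. Call an element polynomial if its coordinates lie in $\C[\lambda]$. We use the following fact:
\begin{equation}\label{poly}
\text{if }\lambda^{-n}\Av\big[\zeta_1\cdots\zeta_n\,e^{\sum Y_k(\zeta_k)}\varphi\big]\text{ is regular, then $\varphi$ is polynomial.}
\end{equation}
Indeed, the coefficient of $\prod y_{k,1}^{a_k-1-e_k}$ is a nonzero multiple of the coordinate of $\varphi$ at $\prod\zeta_k^{e_k}$.

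When $a_k$ divides $j$, set $y_{k,j}=y^P_{j/a_k}$ and $v_{k,j}=v^P_{j/a_k}$. The operators $D_{k,j}=\partial_{y_{k,j}}-\partial_{y_{k,1}}^j$ annihilate $e^Y$, and
\[
D_{k,j}\big(e^Y\Phi(y,v)\big)=e^Y\Phi(v_{k,j}-j\zeta_k^{j-1}v_{k,1},v)
\]
for $v$ independent of $y$. In the first three steps we set $y^0_j=0$ for $j\geq1$, so that $y=m\one+y^\circ$ with $y^\circ\in\cP\oplus\cT$. We write $f^\circ=\chi V_P+V$.

\emph{Step 1.} The coefficient of $y^P_1y^P_j$ in $R_0$ shows that $\Phi(v^P_j,\dot V_P)+j\lambda^{j-1}\Phi(v^P_1,\dot V_P)$ is regular. Taking first $j=1$ and then all $j$, we get $\Phi(\cP,\cP)=0$.

\emph{Step 2.} For $m=2$ we have $\Phi(f^+-y,f^+)=\Phi(f^\circ-y^\circ,f^\circ)-\Phi(\one,\one+y^\circ)$, and the last term contributes a regular series to $\Pi_2$. Hence
\[
\lambda^{-n}\Av\big[\zeta_1\cdots\zeta_n\,e^Y\Phi(f^\circ-y^\circ,f^\circ)\big]
\]
is regular. Multiply by $e^{-Y_P}$ and differentiate in $y^P_j$. By~\eqref{poly}, $\Phi(v^P_j,f^\circ)$ is polynomial, so $\Phi(\cP,\cT)=0$. Applying $D_{k,j}$ instead, we find that
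\begin{equation}\label{kp}
\Phi(v_{k,j}-j\zeta_k^{j-1}v_{k,1},V)\quad\text{is polynomial for all }j\geq1 .
\end{equation}
For $j=a_k$ this says that $\Phi(v_{k,1},v_{k',l})=0$, for $v_{k',l}\in\cT$, unless $k'=k$ and $l<a_k$.

\emph{Step 3.} Let $m=1$. Now $R_1=-(\dot Y_P+\chi/\lambda)\Phi(\one,\dot V_P)+R_1^{\rm tw}$, with $R_1^{\rm tw}$ independent of $y^P$. For $y^\circ=y^P_1v^P_1$ we have $\Pi_1=-\lambda^{-2}e^{y_1^P\lambda}\Av\Phi(f^\circ,f^\circ+\one)$. The last average contains only negative powers of $\lambda$, so the coefficient of $(y^P_1)^2$ in $R_1+\Pi_1$ shows that it vanishes. The coefficient of $y^P_1$ then gives $\Phi(\one,\cP)=0$.

Thus $R_1$ does not depend on $y^P$, and
\[
\partial_{y^P_1}\Pi_1=-\lambda^{-1}\Av\big[e^Y\Phi(V-y^\circ,V+\one)\big]
\]
is regular. Apply $D_{k,j}$, set $y^\circ=0$ and take the coefficient of $\lambda^{-1}$. We obtain
\[
\Phi(v_{k,j},\one)=\frac j{j-1}\,\Phi(v_{k,1},v_{k,j-1}),\qquad j\geq2 .
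\]
For $j\leq a_k$ the left-hand side vanishes by hypothesis. With Step~2 this gives $\Phi(v_{k,1},\cT)=0$. Then $\Phi(\cT,\cT)=0$ by~\eqref{kp}, and $\Phi(\one,\cT)=0$ by the last formula.

\emph{Step 4.} We now know that $\Phi$ vanishes on $\C\one\oplus\cP\oplus\cT$. Restore the $y^0_j$, so that $\Phi(f^+-y,f^+)=-\sum_{j\geq1}y^0_j\Phi(v^0_j,f^+)$. The coefficient of $y^0_j$ in $\Pi_2$, with~\eqref{poly}, gives $\Phi(\cL,\cT)=0$. Hence $R^{\rm tw}_m=0$. The coefficient of $y^P_1y^0_j$ in $R_0$ is
\[
\sum_{l\geq1}\lambda^{-l-1}\big(\Phi(v^0_j,v^P_l)+j\lambda^{j-1}\Phi(v^P_1,v^0_l)\big).
\]
Its residues for $j\geq2$ give $\Phi(v^P_1,\cL)=0$, and its regularity then gives $\Phi(\cL,\cP)=0$.

Now $R_1$ is independent of $y^P$, and the coefficient of $y^P_1y^0_j$ in $\Pi_1$ is $\lambda^{-1}\Phi(v^0_j,\one)$. Hence $\Phi(\cL,\one)=0$. Finally
\[
R_0=\dot Y_0\sum_{j,l\geq1}y^0_j\lambda^{-l-1}\Phi(v^0_j,v^0_l),
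\]
and the argument of Step~1 gives $\Phi(\cL,\cL)=0$.
\end{proof}

\begin{proposition}\label{p:uniq}
If two admissible solutions of {\rm(c)} have the same initial datum, then $F$ and $\bar F$ have the same second derivatives.
\end{proposition}

\begin{proof}
Otherwise the form $\Phi$ defined at the start of section~\ref{s:lin} is nonzero. By Lemma~\ref{l:lin}, each $\Phi(v,v')$ is a linear combination, with constant coefficients, of the $N$ series $\varphi_\phi=\Phi(\one,\phi)$. Since $\Phi$ is a Hessian, $\partial_v\varphi_\phi=\partial_x\Phi(v,\phi)$. This is a linear evolutionary system for $\varphi$ in each time, and $\varphi$ vanishes on the $x$-axis. By induction on the degree in the other times $\varphi=0$. Hence $\Phi=0$, a contradiction.
\end{proof}

\section{From Dubrovin-Zhang to Hirota}

We first prove that $\cD$ satisfies the HQE. By the dimension axiom, a coefficient of $\cD^{-2}\cB(\cD\otimes\cD)$ in all the other variables depends polynomially on the twisted components of $t_0$. It therefore suffices to expand at a generic point $t^\circ$ in the span of the $\phi_{k,p}$.

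\subsection{The quantum connection near $Q=0$}

Let $\lla\,\cdots\rra$ denote the derivatives of $\cF|_{\epsilon=0}$ at $t^\circ$. Let $U$ and $M$ be the quantum multiplications at $t^\circ$ by the Euler field and by $P$. The calibration $S=1+\sum S_lz^{-l}$, with $(S_{l+1}\phi,\phi')=\lla\phi z^l,\phi'\rra$, satisfies~\cite{Giv1}
\begin{gather}
(z\partial_z+U/z-\theta)S=S(z\partial_z+\rho/z-\theta),\qquad zQ\partial_QS=MS-S(P\cup{}),\label{Seq}\\
Q\partial_QU=M+[\theta,M].\label{Ueq}
\end{gather}
We write $\tilde y=(Sy)^+$, $\tilde f_g=Sf_g=\sum J_g^{(l)}(-z)^l$ and $\tilde p_g=(J_g^{(-1)},\one)$. We also have the standard identity
\begin{equation}\label{Sid}
\langle\tilde f_g,\tilde y\rangle=\langle f_g,y\rangle-\lla f_g^+,y\rra .
\end{equation}
By~\eqref{calib} and~\eqref{Seq}, $\partial_\lambda J_g^{(l)}=J_g^{(l+1)}$ and
\begin{equation}\label{fuchs}
(\lambda-U)J_g^{(l+1)}=(\theta-l-\tfrac12)J_g^{(l)},
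\end{equation}
for all $l$ if $g\in K_\C$, and for $l\geq1$ if $g\in\h$. The map $g\mapsto J_g^{(-1)}$ identifies $K_\C$ with the space of solutions for $l=-1$.

\begin{lemma}\label{l:low}
There are polynomials $W_k(\zeta)=\zeta^{a_k}+\dots+\sigma_k\zeta$, whose $a_k-1$ free coefficients are coordinates on the span of the $\phi_{k,p}$, with the following properties. Let $\tilde\zeta_{k,j}\sim\zeta_{k,j}$ be the roots of $W_k=\lambda$, and let $\sigma=\prod\sigma_k$. Then
\[
\tilde p_\alpha=\sum_{k,j}\nu_{k,j}\log\tilde\zeta_{k,j}+(2-n)r\log\lambda+2\pi i\ell-r\log Q+O(Q),
\]
$\tilde p_{B^*}=\log\lambda+O(Q)$, and $\lla P,P,P\rra=\sigma Q+O(Q^2)$.
\end{lemma}

\begin{proof}
Let first $n=1$. By~\cite{MT} the quantum cohomology at $t^\circ$ is described by the Laurent polynomial $W_1+Q/\zeta$, and the $\tilde p_\alpha$ are the integrals of $d\zeta/\zeta$ between the roots of $W_1+Q/\zeta=\lambda$; see also~\cite[\S1]{CvL}. These roots are $\tilde\zeta_{1,j}+O(Q)$ and $Q/\lambda+O(Q^2)$, which gives the first formula. The residue formula for the product gives $\lla P,P,P\rra=\sigma_1Q$.

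In general $\tilde p_g=p_g-\lla f_g^+,\one\rra$. A degree zero map with a twisted marking is concentrated at one orbifold point, and its contribution depends only on the order of that point. It contributes zero if $P$ is inserted. Also $\lla\one,\one\rra=0$. So at $Q=0$ the correction $\lla f_g^+,\one\rra$ is the sum over $k$ of the corrections for $n=1$.

For the term of degree one, degenerate the orbifold into a smooth $\C P^1$ with $n$ rational tails, each carrying one orbifold point. Only one contact profile occurs in degree one. The degeneration formula~\cite{AF} therefore gives a product of $n$ factors, and by the case $n=1$ these are the $\sigma_k$.
\end{proof}

We choose $t^\circ$ so that $0$ and the $N-2$ critical values of the $W_k$ have distinct imaginary parts. Then $\sigma\neq0$. Each critical value exchanges two roots, and these transpositions act transitively on the roots of each $W_k$. Hence the map $\alpha\mapsto\tilde p_\alpha|_{Q=0}$ is injective on the vectors of rank zero in $K_\C$.

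\begin{lemma}\label{l:conv}
The series $U$ converges near $Q=0$, and $\|S_l\|\leq C^l/l!$ there. For small $Q\neq0$ the eigenvalues of $U$ are simple. Two of them are $u_\pm=\pm2\sqrt{\sigma Q}+O(Q)$, and the others tend to the critical values of the $W_k$.
\end{lemma}

\begin{proof}
Write $U=U_0+O(Q)$ and $M=M_0+QM_1+O(Q^2)$. By Lemma~\ref{l:low} the critical values are singular points of~\eqref{fuchs} at $Q=0$, so they are eigenvalues of $U_0$. Moreover $U_0$ is self-adjoint and kills the isotropic vector $P$. So $0$ is a double eigenvalue and the others are simple.

We have $M_0v=(v,P)P$. Hence $\tr M=O(Q)$ and $\tr M^2=2Q(M_1P,P)+O(Q^2)=2\sigma Q+O(Q^2)$. The simple eigenvectors of $U_0$ lift to $\C[[Q]]$, and $M$ acts on them by $O(Q)$. The other two eigenvalues of $M$ are therefore $\pm\sqrt{\sigma Q}+O(Q)$. So the quantum cohomology is semisimple over the field of Puiseux series. Pairing~\eqref{Ueq} with the normalized idempotents shows that the eigenvalues of $M$ are $Q\partial_Q$ of those of $U$. This gives the formula for $u_\pm$.

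If $U_0$ vanished on its generalized kernel, we would have $u_\pm=O(Q)$. Thus $U_0$ has a Jordan block at $0$, its minimal polynomial has degree $N$, and $\one$ is a cyclic vector. Consequently $M$ is the unique polynomial in $U$ of degree less than $N$ with $M\one=P$. This is a holomorphic function of $U$ near $U_0$. So~\eqref{Ueq} is a system of Briot-Bouquet type, and its formal power series solution $U$ converges.

Finally, \eqref{Seq} reads $(l+\operatorname{ad}\theta)S_l=US_{l-1}-S_{l-1}\rho$. Together with $(S_1\one,\one)=0$, this determines the $S_l$ and gives the bound.
\end{proof}

By~\eqref{Sid}, $\tilde T_{g,h}=T(\tilde f_g(\lambda),\tilde f_h(\mu))$ equals $T_{g,h}+\lla f_g^+(\lambda),f_h^+(\mu)\rra$. The last term converges for large $\lambda,\mu$ by Lemma~\ref{l:conv}. We put
\[
\tilde G_{g,h}=G_{g,h}+\lla f_g^+(\lambda),f_h^+(\mu)\rra .
\]
Then $\tilde G$ satisfies~\eqref{transl} with $J$ in place of $I$. Its Taylor coefficients along the diagonal therefore continue analytically along any path that avoids the eigenvalues of $U$.

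\subsection{Reflection vectors}

Take $Q$ in a small sector on which $\sigma Q$ is not real and positive. We continue all functions from $\lambda=+\infty$ along the disjoint rays $u+\mathbb R_{>0}$, where $u$ runs over the eigenvalues of $U$.

Let $R(z)$ be Givental's series~\cite{Giv1}. It intertwines $z\partial_z+\operatorname{diag}(u)/z$ with $z\partial_z+U/z-\theta$, and $R(0)$ maps the standard basis $(\mathbf e_u)$ of $\C^N$ to the normalized idempotents. Put
\[
f^u=\sum_{l\in\Z}(-z)^l\,\partial_\lambda^l\Big(\frac{2}{\sqrt{2(\lambda-u)}}\Big)\mathbf e_u,
\]
where $\partial_\lambda^{-1}$ is integration from $u$. The series $Rf^u$ solves~\eqref{fuchs} for all $l$. Hence $Rf^u=\tilde f_\beta$ for a unique $\beta=\beta_u\in K_\C$. Both $Rf^u$ and the $\tilde f_\alpha$, $\alpha\in K$, satisfy $zQ\partial_Qf=Mf$, so $\beta$ does not depend on $Q$.

\begin{lemma}\label{l:int}
We have $(\beta|\beta)=2$. For every $g\in\h$ the series $\tilde f_g-\frac12(g|\beta)\tilde f_\beta$ is holomorphic at $u$, and for $\lambda>\mu$ on the ray
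\begin{equation}\label{integral}
(g|\beta)\log(\lambda-\mu)+\tilde G_{g,\beta}+c(g,\beta)=-\int_u^\mu\big(J_g^{(0)}(\mu'+\lambda-\mu),J_\beta^{(0)}(\mu')\big)\,d\mu' .
\end{equation}
\end{lemma}

\begin{proof}
By~\eqref{TG} the left-hand side is $\tilde T_{g,\beta}$. All the $J_\beta^{(-l-1)}$, $l\geq0$, vanish at $u$. So for $\lambda\gg\mu$ Taylor's formula turns the series $\tilde T_{g,\beta}$ into the integral, and~\eqref{integral} follows by analytic continuation.

For $l=1$ the system~\eqref{fuchs} has exponents $0,\dots,0,-\frac32$ at $u$. Hence $\tilde f_g-\kappa\tilde f_\beta$ is holomorphic at $u$ for some constant $\kappa$. As $\lambda\to\mu$, the right-hand side of~\eqref{integral} is $2\kappa\log(\lambda-\mu)+O(1)$. Thus $(g|\beta)=2\kappa$.
\end{proof}

The local monodromy at $u$ is therefore the reflection $g\mapsto g-(g|\beta)\beta$.

\begin{lemma}\label{l:refl}
All the $\beta_u$ lie in $K$, and $\beta_{u_+}\equiv\pm\beta_{u_-}$ modulo $\Z\delta$.
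\end{lemma}

\begin{proof}
Suppose that $u$ tends to a critical value of $W_k$. Then $Rf^u$ is holomorphic in $Q$ at $0$. It contains no $\log Q$, so $\beta_u$ has rank zero. Two roots $\tilde\zeta_{k,j}$, $\tilde\zeta_{k,j'}$ meet at the critical value. For a suitable $\ell\in\Z$ the function $\log\tilde\zeta_{k,j}-\log\tilde\zeta_{k,j'}+2\pi i\ell$ changes sign under the local monodromy. It equals $\tilde p_\alpha|_{Q=0}$ for some $\alpha\in K$ of rank zero and norm $2$. By injectivity the reflection sends $\alpha$ to $-\alpha$, so $\beta_u=\pm\alpha$.

Write $\beta_\pm$ for the two remaining vectors, and let $D$ be a small disc centred at $0$. For each $k$ exactly one root $\tilde\zeta_{k,j}$ tends to $0$ as $\lambda\to0$ along the ray. Let $\alpha_0\in K$ have rank one, with $\nu_k$ the corresponding coordinate vectors.

Let $g\in K_\C\oplus\C B^*$. The variation of $\tilde f_g$ around $\partial D$ contains no $\log Q$, so it is the period of a vector of rank zero. At $Q=0$ the variation of $\tilde p_g$ is $2\pi i(g|\alpha_0)$, by Lemma~\ref{l:low}. Hence the monodromy around $\partial D$ is
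\[
g\mapsto g+(g|\alpha_0)\delta .
\]
It is also the product of the reflections in $\beta_\pm$, so $\delta$ is a combination of $\beta_+$ and $\beta_-$. As $\delta$ is orthogonal to both, we can choose the signs so that $\beta_+-\beta_-=\kappa\delta$ with $\kappa\in\C$. The product of the reflections is then $g\mapsto g\pm\kappa(g|\beta_+)\delta$. So $\alpha_0\mp\kappa\beta_+$ is orthogonal to $K_\C\oplus\C B^*$, and is therefore a multiple of $\delta$. Comparing norms gives $\kappa=\pm1$. Changing both signs if necessary, $\beta_+=\alpha_0+\gamma\delta$ with $\gamma\in\C$.

It remains to show that $\gamma\in\Z$. The function $\tilde p_{\beta_+}$ is odd in $\sqrt{\lambda-u_+}$, and $\tilde p_{\beta_+}-2\pi i\kappa$ is odd in $\sqrt{\lambda-u_-}$. Hence
\[
\varphi=2\sqrt{\sigma Q}\,\cosh(\tilde p_{\beta_+}/2)
\]
is holomorphic in $D$, and $\varphi(u_\pm)=\pm2\sqrt{\sigma Q}$. By Lemma~\ref{l:low}, as $Q\to0$ it converges on $\partial D$, and hence in $D$, to a holomorphic function $\varphi_0=\pm e^{\pi i\gamma}\lambda+O(\lambda^2)$. But by Lemma~\ref{l:conv}
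\[
\varphi_0'(0)=\lim_{Q\to0}\frac{\varphi(u_+)-\varphi(u_-)}{u_+-u_-}=1.
\]
So $\gamma\in\Z$.
\end{proof}

\subsection{Reduction to KdV}

Let $\cA(y)\in\C[y][[\epsilon]]$ be the total ancestor potential at $t^\circ$, evaluated at $\epsilon y$ and normalized by $\cA(0)=1$. In the variable $y$ the vertex operators are those of section~1 with $\epsilon=1$. Let $\tilde Z(\xi)$ be defined like $Z(\xi)$, with $\tilde f$ and $\tilde G$. At $t=t^\circ+\epsilon\eta$, the relation between descendents and ancestors~\cite{Giv1} and~\eqref{Sid} give
\begin{equation}\label{anc}
\frac{Z(\xi)(\cD\otimes\cD)}{\cD(t)^2}=\frac{e^{\lla y,y\rra/4}}{\cA(\tilde\eta)^2}\;\big(\tilde Z(\xi)(\cA\otimes\cA)\big)\big(\tilde\eta+\tfrac12\tilde y,\ \tilde\eta-\tfrac12\tilde y\big).
\end{equation}

By the Givental-Teleman theorem~\cite{Giv1,Tel}, applied over the field of Puiseux series,
\[
\cA=\mathrm{const}\cdot\widehat R\,\prod_u\cA_u .
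\]
Each $\cA_u$ is the Witten-Kontsevich tau function with translated times and rescaled $\epsilon$. The operator $\widehat R$ is a linear substitution composed with the exponential of a second order differential operator with constant coefficients, and it preserves $\C[y][[\epsilon]]$. By this formula and Lemma~\ref{l:conv}, the coefficients of $\cA$, which lie in $\C[[Q]]$, converge. The formula then holds for small complex $Q\neq0$.

We use two facts from~\cite{Giv2}, both in the ring $\C[y]((\sqrt{\lambda-u}))[[\epsilon]]$ or its analogue for two copies of $y$. First, if $f$ is $f^u$, or a combination of its derivatives such as $f_\xi$, then
\begin{equation}\label{Rconj}
e^{\Theta(f,f)/2}\,\Gamma^{Rf}\widehat R=\widehat R\,\Gamma^f,\qquad\Theta(f,f')=T(Rf,Rf')-T(f,f').
\end{equation}
Second, the KdV hierarchy says that
\begin{equation}\label{kdv}
\frac{\Gamma^{f^u/2}\otimes\Gamma^{-f^u/2}-\Gamma^{-f^u/2}\otimes\Gamma^{f^u/2}}{2\sqrt{\lambda-u}}\,(\cA_u\otimes\cA_u)
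\end{equation}
is regular at $u$, that is, contains only nonnegative integer powers of $\lambda-u$.

To exploit~\eqref{kdv}, let $\cV=\C[\varphi_1,\varphi_2,\dots]\otimes\bigoplus_{d\in\Z}\C e^d$ be the vertex superalgebra of the lattice $\Z$. Put $\varphi(\mu)=\sum\varphi_j\mu^j/j$. The field $Y(e^{\pm1},\mu)$ shifts $\varphi(\mu')$ by $\pm\log(1-\mu'/\mu)$, multiplies by $e^{\pm\varphi(\mu)}$, and sends $e^d$ to $\mu^{\pm d}e^{d\pm1}$. By the boson-fermion correspondence, $\cV$ is the tensor product of the Fock spaces of the two neutral fermions $\psi_\pm=e^1\pm e^{-1}$. Taking the $\varphi_{[j]}$ at the point $0$, define
\[
\Psi_d=s^{d^2/2}\exp\Big(d\,\varphi_{[0]}+\sum_{j\geq1}j\,\varphi_{[j]}^2\Big)e^d .
\]

\begin{lemma}\label{l:twist}
The coefficients of $\sum_di^d\Psi_d$, as a series in $s^{1/2}$, lie in the subalgebra generated by $\psi_-$.
\end{lemma}

\begin{proof}
Write $\mu=s(q+q^{-1})$ with $q^{-1}=s/\mu+\cdots$. The shift in $Y(e^{\pm1},\mu)$ acts by
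\[
\varphi_{[0]}\mapsto\varphi_{[0]}\pm\log(sq/\mu),\qquad\varphi_{[j]}\mapsto\varphi_{[j]}\mp q^{-j}/j .
\]
With $\Xi=\sum_j\varphi_{[j]}(q^j-q^{-j})$, this gives
\[
Y(e^{\pm1},\mu)\Psi_{d\mp1}=s^{-1/2}\,\frac{q^{\pm d}e^{\pm\Xi}}{q-q^{-1}}\,\Psi_d .
\]
Therefore
\[
Y(\psi_+,\mu)\sum_di^d\Psi_d=s^{-1/2}\sum_di^{d-1}\,\frac{q^de^\Xi-q^{-d}e^{-\Xi}}{q-q^{-1}}\,\Psi_d .
\]
The coefficient of each basis vector of $\cV$ on the right is a Laurent polynomial in $q$ invariant under $q\mapsto q^{-1}$, hence a polynomial in $\mu$. So all annihilation modes of $\psi_+$ kill the sum.
\end{proof}

The polynomials in two copies of the variables of $\cA_u$ form a twisted $\cV$-module, by the standard construction~\cite{BK}. Its fields are given by
\[
\cY\Big(e^{d\varphi_{[0]}+\sum\gamma_j\varphi_{[j]}}e^d,\lambda\Big)=Z^u(d,\gamma_1,\gamma_2,\dots),
\]
where $Z^u$ is defined like $Z$, with $\frac12f^u$ in place of $f$, and with
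\[
T\big(\tfrac12f^u(\lambda),\tfrac12f^u(\mu)\big)-\tfrac12\log(\lambda-\mu)=-\log\big(\sqrt{\lambda-u}+\sqrt{\mu-u}\big)
\]
in place of $G$. The operator in~\eqref{kdv} is $\cY(\psi_-,\lambda)$. It involves only integer powers of $\lambda-u$, and its annihilation modes kill $\cA_u\otimes\cA_u$. The formula for the $j$-th products of fields then shows, by induction, that $\cY(v,\lambda)(\cA_u\otimes\cA_u)$ is regular at $u$ for every $v$ in the subalgebra generated by $\psi_-$.

\begin{lemma}\label{l:string}
Let $\beta=\beta_u$ and $\alpha\in K$. The part of $\cD^{-2}\cB(\cD\otimes\cD)$ indexed by the coset $\alpha+\Z\beta$ is regular at $u$.
\end{lemma}

\begin{proof}
The prefactor in~\eqref{anc} and the substitution~\eqref{constr} preserve regularity, so we may work with $\tilde Z(\xi)(\cA\otimes\cA)$. Write $\xi=\xi'+\xi''$, where the entries of $\xi'$ are orthogonal to $\beta$ and $\xi''=(d,\gamma_1,\gamma_2,\dots)\beta/2$. Here $d=(\xi_0|\beta)$ runs over a residue class modulo $2$, while $\xi'_0$ is fixed.

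By Lemma~\ref{l:int}, $\tilde f_{\xi'}$ is holomorphic at $u$. So is $\tilde G(\xi',\xi')$, by~\eqref{transl}. Hence $\tilde Z(\xi')$ preserves regularity at $u$. Expanding~\eqref{integral} at $u$ and using~\eqref{omega}, we get
\[
\tilde Z(\xi)=i^{\,d\,\omega(\alpha,\beta)}\,\tilde Z(\xi')\,\tilde Z(\xi'').
\]
The composition is well defined, because the creation part of $\tilde f_\beta$ vanishes at $u$. By~\eqref{integral} for $g=\beta$ and by~\eqref{Rconj},
\[
\tilde Z(\xi'')(\widehat R\otimes\widehat R)=(\widehat R\otimes\widehat R)\,Z^u(d,\gamma_1,\gamma_2,\dots).
\]

When $\xi_0$ increases by $\beta$, the number $d$ increases by $2$. The sign $(-1)^{(\xi_0|\xi_0)/2}$ is multiplied by $(-1)^{d+1}$, and $i^{\,d\,\omega(\alpha,\beta)}$ is multiplied by $(-1)^{\omega(\alpha,\beta)}=(-1)^d$. Their product is thus a constant multiple of $i^d$. Moreover $(\xi_0|\xi_0)=(\xi_0'|\xi_0')+d^2/2$. The average $\E$ factors as an average $\E'$ over $\xi'$ times $\exp(\sum j\partial^2_{\gamma_j})$ at $\gamma=0$. Up to a constant and a power of $s$, the sum over the coset is therefore
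\[
\E'\,\tilde Z(\xi')\,(\widehat R\otimes\widehat R)\;\cY\Big(\sum_{d\equiv(\alpha|\beta)\ (\mathrm{mod}\ 2)}i^d\Psi_d,\ \lambda\Big)\Big(\prod_{u'}\cA_{u'}\otimes\prod_{u'}\cA_{u'}\Big).
\]
This is regular at $u$ by Lemma~\ref{l:twist}.
\end{proof}

\subsection{End of the proof}

\begin{proposition}\label{p:D}
The total descendent potential $\cD$ satisfies the HQE.
\end{proposition}

\begin{proof}
Fix $m$ and a monomial in $s,\epsilon,\eta,y$. Let $C_\alpha(\lambda,Q)$ be its coefficient in the term of $\alpha$. By~\eqref{anc}, $Q^{-r(r-m)}C_\alpha$ is holomorphic in $Q$ near $0$, and is multivalued and holomorphic in $\lambda$ away from the eigenvalues of $U$. We must show that each Laurent coefficient of $\sum_\alpha C_\alpha$ in $Q$ is a polynomial in $\lambda$. Such a coefficient is a finite sum, and is multivalued and holomorphic away from the eigenvalues of $U_0$.

Let $D$ be a small disc centred at an eigenvalue of $U_0$. For small $Q$ it contains either one eigenvalue of $U$ or the pair $u_\pm$. By Lemma~\ref{l:refl}, the corresponding vectors $\beta_u$ generate the same subgroup $\Z\beta$ of $K/\Z\delta$. Group the $C_\alpha$ by cosets of $\Z\beta$. Each coset has finitely many nonzero terms, since $(\beta|\beta)>0$.

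For $Q$ in our sector, Lemma~\ref{l:string} shows that the sum over a coset is single-valued and holomorphic in $D$. Near $\partial D$ this sum is meromorphic in $Q$ at $0$. Its single-valuedness along $\partial D$, and the vanishing of its integrals against $\lambda^jd\lambda$, $j\geq0$, are analytic identities in $Q$. They therefore hold for each Laurent coefficient in $Q$, so these coefficients extend holomorphically to $D$.

Only finitely many cosets contribute to a given power of $Q$. Hence each coefficient of $\sum C_\alpha$ continues holomorphically, along the horizontal rays, to all the eigenvalues of $U_0$. The loops defined by these rays generate the fundamental group of the complement, so the coefficient is entire. It has polynomial growth at infinity, and is therefore a polynomial.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Assume (a). By~\eqref{expand}, the coefficient in $\tau^{-2}\cB(\tau\otimes\tau)$ of a monomial in $s$, $y$, $\log\lambda$ and a root of $\lambda$ is a series in $Q$ and $\epsilon$. Its terms are polynomials in $\exp(\partial_x^2F/4)$ and in the derivatives of $F$ of order at least two. By~\eqref{dz} it is the value on $w$ of an element of $\cR[Q^{-1}]$ that does not depend on $\tau$. The elements which the HQE require to vanish do vanish for $\tau=\cD$, by Proposition~\ref{p:D}. Hence they are zero, by section~\ref{s:dz}, and (b) holds.

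Clearly (b) implies (c). Assume (c), and let $\bar\tau$ be a tau function of the Dubrovin-Zhang hierarchy with the same initial datum. We have just seen that $\bar\tau$ satisfies (c). By Proposition~\ref{p:uniq}, $F$ and $\bar F$ have the same second derivatives, so $F$ solves~\eqref{dz}.

The last assertion follows from Proposition~\ref{p:uniq}, since the string equation gives the initial datum of $\cD$.
\end{proof}

\section{On the form of the equations in the Fano case}

If $\chi>0$, then $K/\Z\delta$ is a root lattice of type A, D or E. Only $\alpha=0$ and the roots contribute to the coefficient of $s^2$. Let $X_g=\epsilon^{-1}\langle\dot f_g,t\rangle-\epsilon\,\partial_{\dot f_g^+}$, and let $g$ run over an orthonormal basis of $\h$. From the formulas of section~1 one finds $\sum_g\partial_\lambda\partial_\mu G_{g,g}(\lambda,\lambda)=\sum_k(a_k^2-1)/(12a_k\lambda^2)$. The dependence of~\eqref{constr} on $s$ only adds a regular term at this order. Theorem~\ref{main} thus takes the following form.

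\begin{corollary}
Let $\chi>0$. An admissible $\tau$ is a tau function of the Dubrovin-Zhang hierarchy if and only if
\[
\Big(\sum_{(\alpha|\alpha)=2}b_\alpha\,\Gamma^{f_\alpha}\otimes\Gamma^{-f_\alpha}-\frac12\sum_g:\!(X_g\otimes1-1\otimes X_g)^2\!:-\sum_k\frac{a_k^2-1}{12a_k\lambda^2}\Big)(\tau\otimes\tau),
\]
divided by $\tau^2$ and restricted to $\langle f_A,y\rangle=m$, is regular for $m=0,1,2$. In that case it is regular for all $m\in\Z$.
\end{corollary}

This is a Casimir operator of Kac-Wakimoto type, as in~\cite{MST}. The logarithmic flows enter through the constraint and through the pair $A,A^*$ in the Virasoro term. In particular the corollary provides the extended hierarchies of types $E_6$, $E_7$, $E_8$. For $\C P^1$, the coefficient of $\lambda^{-4}$ at $m=0$, $y=0$ is the Toda equation
\[
\epsilon^2\partial_P^2\log\tau=Q\,\frac{\tau(x+\epsilon)\,\tau(x-\epsilon)}{\tau(x)^2}.
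\]

\begin{remark}
In Theorem~\ref{main} the Dubrovin-Zhang equations take the place of the Lax equations of~\cite{CvL,CM2}; we do not obtain a Lax operator in the new cases. Nor does the proof cover orbifold curves of positive genus, whose quantum cohomology is not semisimple.
\end{remark}

\end{document}
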